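# The local limits of Dyson Brownian motion, and the Pearcey$_\beta$ process

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\beta>0$ and arbitrary deterministic initial data, we prove that the microscopic space-time statistics of $\beta$-Dyson Brownian motion are determined by the local shape of the free convolution and by the elapsed time. No regularity and no rate of convergence are assumed. We classify the limits that arise when the elapsed time is microscopically long. In particular, we construct the Pearcey$_\beta$ process for all $\beta>0$ and prove that it is the universal limit where two components of the support merge. The proof uses a local law with no logarithmic loss and an $L^1$ inequality for coupled counting functions.

## 1. Introduction

Fix $\beta>0$. A *Dyson Brownian motion* (DBM) is a solution $x_1\le\dots\le x_N$ of
$$dx_i=\sqrt{2/\beta}\,dB_i+\Big(\sum_{j\ne i}\frac1{x_i-x_j}-a\Big)dt,\qquad t\ge t_0,\tag{1.1}$$
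with deterministic initial positions and a constant $a\in\mathbb R$. The usual macroscopic normalization is $\lambda(t)=x(t/N)$ with $a=0$. For $z$ in the upper half-plane $\mathbb H$, put
$$\mu_t=\sum_i\delta_{x_i(t)},\qquad m_t(z)=a+\int\frac{\mu_t(dp)}{p-z}.$$
The deterministic approximation of $m_t$ is the holomorphic map $M_t:\mathbb H\to\mathbb H$ solving
$$M_t(z)=m_{t_0}\big(z+(t-t_0)M_t(z)\big).$$
It equals $a+\int(p-z)^{-1}\nu_t(dp)$. Up to translation, $\nu_t/N$ is the free convolution of $\mu_{t_0}/N$ with the semicircle law of variance $N(t-t_0)$. For $t<t_0$ we freeze all these objects at their initial values.

Huang and Xu [HX] proved, for $\beta\ge1$ and arbitrary bounded initial data, that the particles stay macroscopically close to $\operatorname{supp}\nu_t$, even while its components merge. We determine the microscopic law of the particles for arbitrary initial data.

### Results

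Let $X$ be a DBM with $a=t_0=0$. To zoom in at $(t,E)$, choose $\ell>0$ and $\alpha\in\mathbb R$, and set
$$x_i(u)=\ell^{-1}\big(X_i(t+\ell^2u)-E+\alpha\ell^2u\big).\tag{1.2}$$
This is a DBM started at time $-t/\ell^2$, with $a=-\alpha\ell$ and $M_0(z)=\ell\,(M^X_t(E+\ell z)-\alpha)$.

**Theorem 1 (universality).** *Let $x^n$ be DBMs started at times $-T_n\le0$, with arbitrary particle numbers, constants $a_n$ and initial positions. Suppose that*
$$T_n\to T\in[0,\infty],\qquad M_0^n\to M\ \text{ pointwise, for some }M:\mathbb H\to\mathbb H.\tag{H}$$
*Then $m^n$ converges in law in $C((-\infty,0]\times\mathbb H)$, with the locally uniform topology. The limit law $\mathcal L_\beta(M,T)$ depends only on $\beta$, $M$ and $T$. In particular, $(\mu^n_t)_{t\le0}$ converges in law as a continuous process of point measures in the vague topology.*

Hypothesis (H) always holds along a subsequence at the natural microscopic scale. Indeed, for $N\ge2$, $t>0$ and any $E$, there is a unique $\ell$ with $\ell\operatorname{Im}M_t^X(E+i\ell)=1$. Taking $\alpha=\operatorname{Re}M_t^X(E+i\ell)$ gives $M_0(i)=i$, and Montel's theorem applies.

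**Theorem 2 (classification).** *For $T=\infty$, the functions $M$ that occur in* (H) *are exactly the following.*

1. *The constants in $\mathbb H$.*
2. *The inverses of the maps $Z:\Omega_Z\to\mathbb H$, where*
$$Z(w)=c_0+c_1w+c_2w^2-dw^3+\sum_{|p_j|\le1}\frac1{w-p_j}+\sum_{|p_j|>1}\frac{w^3}{p_j^3(w-p_j)}\tag{1.3}$$
*and $\Omega_Z=\{w\in\mathbb H:\operatorname{Im}Z(w)>0\}$ is nonempty. Here $c_k,p_j\in\mathbb R$, $d\ge0$ and $\sum_j(1+p_j^2)^{-2}<\infty$. Each such map is a conformal bijection.*

*Distinct $M$ give distinct laws $\mathcal L_\beta(M,\infty)$.*

We define the **Pearcey$_\beta$ process** as the limit associated with $Z(w)=-w^3$. Its deterministic density at time $0$ is $\sqrt3\,|x|^{1/3}/(2\pi)$.

The three basic limits arise under explicit Lindeberg-type conditions. Write $X_i=X_i(0)$. Choose $t>0$ and $q\in\mathbb H\cup\mathbb R$ with $t\sum_i|X_i-q|^{-2}=1$, and put
$$E=q+t\sum_i\frac1{q-X_i}\in\mathbb R,\qquad \alpha=\frac{\operatorname{Re}q-E}{t},\qquad s_k=\sum_i(X_i-q)^{-k}.$$
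This is Biane's parametrization of $\operatorname{supp}\nu_t$ [Bi]. The density at $E$ is $\operatorname{Im}q/(\pi t)$. A gap closes at $(t,E)$ when $q$ is real and $s_3=0$.

**Corollary 3.** *Consider any sequence of such data. In each case below, the process* (1.2) *converges on the whole time axis, and $T=\infty$.*

* **(a) Bulk.** *If $\sum_i(\operatorname{Im}q/|X_i-q|)^4\to\infty$, take $\ell=t/\operatorname{Im}q$. Then $M\equiv i$, and the limit at time $0$ is $\mathrm{Sine}_\beta$ with intensity $1/\pi$.*
* **(b) Edge.** *If $q$ is real, $s_3<0$ and $s_4/|s_3|^{4/3}\to0$, take $\ell=t|s_3|^{1/3}$. Then $Z=w^2$, and the limit at time $0$ is $\mathrm{Airy}_\beta$.*
* **(c) Cusp.** *If $q$ is real, $\max_i(X_i-q)^{-4}/s_4\to0$ and $s_3/s_4^{3/4}\to-c$, take $\ell=ts_4^{1/4}$. Then $Z=cw^2-w^3$. At the closing of a gap, $c=0$ and the limit is* Pearcey$_\beta$.

In the setting of [HX], part (c) applies to every gap closing for which $q$ stays at positive distance from the initial particles, and then $\ell\asymp N^{-3/4}$.

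Part (a) holds at fixed energy. It applies as soon as the number of initial particles within $\operatorname{Im}q$ of $\operatorname{Re}q$ diverges. For initial spacings of order $1/N$, this requires only that the macroscopic time be $\gg1/N$.

The main a priori estimate is of independent interest.

**Theorem 4 (local law).** *There is $c=c(\beta)>0$ such that for every DBM, every $t$, every $z\in\mathbb H$ and every $\lambda>0$,*
$$\mathbb P\big(|m_t(z)-M_t(z)|>\lambda/\operatorname{Im}z\big)\le2e^{-c\lambda^2}.$$

### Previous results

**Cusp.** For $\beta=2$ the Pearcey process is determinantal [TW], and its universality is known [EKS, NV]. Several deformations of the Airy and Pearcey processes are also known for $\beta=2$ [AFM, ADMV, NV]. For $\beta=1$, existence and universality were proved in [CEKS]. For general $\beta$, Forrester and Liu [FL] found Pearcey-type limits of averaged products of characteristic polynomials. To my knowledge, no cusp process had been constructed for non-classical $\beta$.

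**Edge.** Universality was proved under square-root or lower-density hypotheses in [LY, AH, AgH]. The Airy$_\beta$ line ensemble was constructed for all $\beta>0$ in [GXZ, HZ]. Huang, Xu and Xu [HXX] recently proved convergence to it, for all $\beta>0$, at regular square-root edges.

**Bulk.** Fixed-energy universality was proved in [LSY] for mesoscopically regular initial data and macroscopic times at least $N^{-1+\varepsilon}$. For rational $\beta$, loop equations characterize $\mathrm{Sine}_\beta$ and $\mathrm{Airy}_\beta$ [BH].

**Finite $T$.** Assiotis and Li [AL] proved convergence to infinite systems under essentially optimal conditions for $\beta=2$, and for regular initial data when $\beta\ge1$.

**Local laws.** The local law for DBM in [HL] has logarithmic losses. A loss-free law for equilibrium $\beta$-ensembles is in [BMP].

Our results cover all these regimes, and the transitions between them, for all $\beta>0$ and without regularity assumptions. They concern (1.1) with no external potential. The convergence is local, and we obtain no rate.

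The proof borrows several ideas. We use characteristics as in [HL, HX], and the synchronous coupling of [BEYY]. Testing the coupling against a kernel that moves along a characteristic is inspired by Bourgade's observable [Bo]. Lemma 8 is an analogue of the entropy inequality for attractive particle systems [Re]. Working with the Stieltjes transform as the state follows [HZ].

## 2. Preliminaries

We use two standard facts.

First, by [CL], equation (1.1) has a unique ordered strong solution for every $\beta>0$, and each $|x_i-x_j|^{-1}$ is locally integrable in time. In particular, the particles are distinct at almost every time. With $\kappa=1/\beta-1/2$, Itô's formula gives
$$dm_t=(m_tm_t'+\kappa m_t'')\,dt+d\mathcal N_t,\qquad d\mathcal N_t(z)=-\sqrt{2/\beta}\sum_i\frac{dB_i}{(x_i-z)^2}.\tag{2.1}$$

Second, by [Bi], $\nu_t$ has no atoms for $t>t_0$, and for $t_0\le s\le t$,
$$M_t(z)=M_s\big(z+(t-s)M_t(z)\big),\qquad M_t\big(w-(t-s)M_s(w)\big)=M_s(w).\tag{2.2}$$
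The second identity holds whenever both arguments lie in $\mathbb H$.

Write $z=E+i\eta$. For $f(z)=a+\int(p-z)^{-1}\nu(dp)$ with $\nu$ a finite positive measure, define
$$\gamma[f]=f'-\frac{\operatorname{Im}f}{\eta},\qquad Q[f]=-\operatorname{Re}\gamma[f]=2\eta^2\int\frac{\nu(dp)}{|p-z|^4}.$$
With $r=(p-z)^{-1}$ we have $r-\bar r=2i\eta|r|^2$. Hence
$$\gamma[f]=2i\eta\int r|r|^2d\nu,\qquad i\gamma[f]+\eta f''=4i\eta^2\int r^2|r|^2d\nu.$$
Using Cauchy–Schwarz in the first integral, we obtain
$$|\gamma[f]|^2\le2Q[f]\operatorname{Im}f/\eta,\qquad |i\gamma[f]+\eta f''|\le2Q[f].\tag{2.3}$$
The Nevanlinna representation also gives
$$\eta|f(z)|\le C(1+|z|^2)|f(i)|.\tag{2.4}$$

Let $f_1,f_2$ be two such functions, with measures $\nu_1,\nu_2$. Let $\varphi$ be supported in an interval $I$ of length at most $K\ell$, with $|\varphi^{(k)}|\le K\ell^{-k}$ for $k\le2$. Then
$$\Big|\int\varphi\,d(\nu_1-\nu_2)\Big|\le C_K\,\ell^{-2}\int_{I\times(0,\ell)}\eta\,|f_1-f_2|\,d^2z.\tag{2.5}$$
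This is the Helffer–Sjöstrand formula. The extension $\varphi(E)+i\eta\varphi'(E)$, smoothly cut off between heights $\ell/2$ and $\ell$, has $\bar\partial$-derivative $O(|\eta|/\ell^2)$.

**Lemma 5.** *Under* (H), *$M^n_t(z)$ converges locally uniformly on $(-\infty,0]\times\mathbb H$. The limit $M_t$ is determined by*
$$M_t\big(z+(|t|\wedge T)M(z)\big)=M(z).\tag{2.6}$$
*On compact sets, for every $p\ge2$,*
$$\|m_t^n(z)-m_s^n(w)\|_p\le C_p\big(|t-s|^{1/2}+|z-w|\big).\tag{2.7}$$
*The fields $m^n$ are tight.*

*Proof.* Let $t_n\to t$. By (2.2) and Montel's theorem, $M^n_{t_n}$ is precompact and its limit points satisfy (2.6). The argument of $M_t$ in (2.6) ranges over an open set, so the limit point is unique.

By Theorem 4, proved next, and Cauchy's formula, $m^n_t$ and its $z$-derivatives have bounded moments on compact sets. The bracket of $\mathcal N$ grows at rate at most $2\operatorname{Im}m_t/(\beta\eta^3)$. So (2.7) follows from (2.1) and the Burkholder–Davis–Gundy inequality. Kolmogorov's criterion gives tightness. ∎

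**Remark.** Convergence also propagates forward. Suppose that $s\ge -T_n$, that $M_s^n\to f:\mathbb H\to\mathbb H$, and that $\operatorname{Im}w>u\operatorname{Im}f(w)$ for some $w$. The second identity in (2.2) then shows in the same way that $M^n_{s+u}$ converges. Thus Theorem 1 extends to all positive times if $M(iy)=o(y)$. It also applies whenever the initial Stieltjes transforms converge to some $f:\mathbb H\to\mathbb H$, for elapsed times $u$ with $u\lim_{y\to\infty}\operatorname{Im}f(iy)/y<1$.

## 3. The local law

Set
$$U_t(z)=\eta\,(m_t-M_t)(z),\qquad L=\eta\operatorname{Im}M_t(z),\qquad G=\eta^2Q[M_t](z).$$
We prove Theorem 4 together with the following refinement.

**Lemma 6.** *$\|U_t(z)\|_4\to0$ as $(1+G)/L\to0$, uniformly over all DBMs, $t$ and $z$.*

*Proof of Theorem 4 and Lemma 6.* Constants depend only on $\beta$. Let $\Phi=\sup_{t,z}\|U_t(z)\|_{\psi_2}$, where $\|\cdot\|_{\psi_2}$ is the sub-Gaussian norm. Since $|U|\le2N$, we have $\Phi<\infty$. We shall derive a self-improving bound on $\Phi$.

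**Step 1: the equation along a characteristic.** Fix $t\ge t_0$ and $z$. For $s\in[t_0,t]$ put
$$v=\operatorname{Im}M_t(z),\qquad z_s=z+(t-s)M_t(z),\qquad \eta_s=\operatorname{Im}z_s.$$
Functions at time $s$ are evaluated at $z_s$. Write $\Delta_s=m_s-M_s$, $\gamma_s=\gamma[M_s]$ and $V_s=U_s-i\kappa$. Since $M_s(z_s)$ is constant, (2.1) gives $d\Delta=(\Delta m'+\kappa m'')ds+d\mathcal N$. Therefore
$$dV_s=(\gamma_s+\Delta_s')V_s\,ds+\kappa r_s\,ds+\eta_s\,d\mathcal N_s,\tag{3.1}$$
where $r_s=(i\gamma_s+\eta_sM_s'')+i\Delta_s'+\eta_s\Delta_s''$.

Let $\Pi_s=\exp\int_s^t\gamma_u\,du$. Differentiating (2.2) gives $M_s'(z_s)=M_t'(z)/(1+(t-s)M_t'(z))$, so
$$\Pi_s=\frac{\eta\,(1+(t-s)M_t'(z))}{\eta+(t-s)v}.$$
It follows that $|\Pi_s-1|\le\varepsilon:=\eta|\gamma_t|/v$. We have $\varepsilon\le2$, and $\varepsilon^2\le2G/L$ by (2.3). Since $\operatorname{Re}\gamma_s=-Q[M_s]$,
$$|\Pi_s|\le1,\qquad\int_{t_0}^t|\Pi_s|\,Q[M_s]\,ds=1-|\Pi_{t_0}|\le\varepsilon.\tag{3.2}$$

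**Step 2: a tail bound.** Let
$$J_s=\int_{t_0}^s\big(|\Delta_u|/\eta_u+|\Delta_u'|+\eta_u|\Delta_u''|\big)du,\qquad I_s=\int_{t_0}^s\Delta'_u\,du.$$
Cauchy's formula and Minkowski's inequality give $\|J_t\|_{\psi_2}\le C\Phi\int\eta_s^{-2}ds\le C\Phi/L$. Solving (3.1) with $V_{t_0}=-i\kappa$ gives
$$U_t=i\kappa(1-e^{I_t}\Pi_{t_0})+e^{I_t}\int_{t_0}^t\Pi_se^{-I_s}\big(\kappa r_s\,ds+\eta_s\,d\mathcal N_s\big).$$
On $\{J_t\le K\}$, the first term and the $ds$ term are at most $Ce^{2K}(\varepsilon+K)$, by (2.3) and (3.2).

The total bracket of $\eta_s\,d\mathcal N_s$ is $\beta^{-1}Q[m_s]ds$, and $Q[m_s]\le Q[M_s]+|\Delta_s|/\eta_s+|\Delta'_s|$. So the stochastic integral, stopped when $J$ exceeds $K$, has bracket at most $e^{2K}(\varepsilon+K)/\beta$. The exponential martingale inequality now gives, for all $K,\lambda>0$,
$$\mathbb P\Big(|U_t(z)|>Ce^{2K}\big(\varepsilon+K+\lambda\sqrt{\varepsilon+K}\big)\Big)\le4e^{-\lambda^2}+2e^{-(KL/(C_1\Phi))^2}.\tag{3.3}$$

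**Step 3: closing the estimate.** Let $K,\lambda\ge1$ and $L_*=C_1\Phi\lambda/K$. If $L\ge L_*$, then (3.3) gives $\mathbb P(|U_t(z)|>C_K\lambda)\le6e^{-\lambda^2}$.

Suppose $L<L_*$. If $L_*\ge N$, then $|U|\le2L_*$. Otherwise, since $y\operatorname{Im}M_t(E+iy)$ increases to $N$, there is $z'=E+i\eta'$ with $\eta'>\eta$ and $\eta'\operatorname{Im}M_t(z')=L_*$. For $f=m_t$ and $f=M_t$, monotonicity of $y\operatorname{Im}f(E+iy)$ gives
$$|f(z)-f(z')|\le\int_\eta^{\eta'}\frac{\operatorname{Im}f(E+iy)}{y}\,dy\le\frac{\eta'\operatorname{Im}f(z')}{\eta}.$$
Hence $|U_t(z)|\le2|U_t(z')|+2L_*$.

In every case,
$$\mathbb P\big(|U_t(z)|>2(C_K+C_1\Phi/K)\lambda\big)\le6e^{-\lambda^2}.$$
Thus $\Phi\le C_2(C_K+\Phi/K)$, with $C_2\ge1$ independent of $K$. Taking $K=2C_2$ proves Theorem 4.

Finally, let $(1+G)/L\to0$, so that $\varepsilon\to0$. Taking $K=L^{-1/2}$ in (3.3) gives $U_t(z)\to0$ in probability. Theorem 4 upgrades this to convergence in $L^4$. ∎

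## 4. Comparing two systems

Let $x=x^n$ and $y=y^n$ satisfy (H) with the same $(M,T)$. Their particle numbers may differ. A bar denotes an average over the two systems, as in $\bar\mu=(\mu^x+\mu^y)/2$, $\bar m$ and $\bar a$. In Sections 4 and 5, $M_t$ denotes the common limit from Lemma 5.

Fix $z_0$ with $\operatorname{Im}z_0=1$. If $M$ is nonconstant, require $M'(z_0)\ne0$. Put
$$\xi=M(z_0),\qquad v=\operatorname{Im}\xi,\qquad z_t=z_0-t\xi=E_t+i\eta_t,\qquad G_t=\eta_t^2Q[M_t](z_t).$$
Then $\eta_t=1+v|t|$, and $M_t(z_t)=\xi$ for $-T\le t\le0$.

We work on the time interval $[-S,0]$.

* If $T=\infty$, then $S$ is a large constant, sent to infinity after $n$.
* If $T<\infty$, then $S=\min(T_n^x,T_n^y)$.

Constants $C$ are independent of $n$ and $S$. In this section, $o(1)$ refers to $n\to\infty$ and is uniform in $t\in[-S,0]$.

### 4.1 Counting functions

Label each system increasingly by an interval of integers, and pad it with $-\infty$ on the left and $+\infty$ on the right. Let $\sigma_i=1$ if $x_i\ge y_i$, and $\sigma_i=-1$ otherwise. Let $I_i=[x_i\wedge y_i,\,x_i\vee y_i)$. Define
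$$g_t(s)=\max\{i:y_i\le s\}-\max\{i:x_i\le s\}=\sum_i\sigma_i\mathbf 1_{I_i}(s).$$
Because both systems are ordered, intervals of opposite signs are disjoint. Hence $|g|=\sum_i\mathbf 1_{I_i}$. By shifting the labels of $y$, we can add any integer to $g$.

Let $g^\ell$ be the convolution of $g$ with a fixed smooth probability density rescaled to $[-\ell,\ell]$. Put
$$c_t=g_t^{\eta_t}(E_t),\qquad\omega_t(r)=\frac1{r\eta_t}\int_{|s-E_t|\le r\eta_t}|g_t-c_t|\,ds.$$
The quantity $\omega_t(r)$ does not depend on the labelling. The moment bounds below use only the marginal laws of $x$ and $y$, so they hold in every coupling.

**Lemma 7.** *Fix $r_1$. For large $n$, all $t\in[-S,0]$ and $1\le r\le r_1$,*
$$\|\omega_t(r)\|_4\le C\log\big(r(2+G_t)\big),\tag{4.1}$$
*with $C$ independent of $r_1$.*

*Proof.* If $|s-s'|\le\ell$ and $\ell/2\le\ell'\le\ell$, then $g^\ell(s)-g^{\ell'}(s')=\int\varphi\,d(\mu^y-\mu^x)$ with $\varphi$ as in (2.5). We have
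$$\eta|m^x-m^y|\le|U^x|+|U^y|+\eta|M^x-M^y|.\tag{4.2}$$
The integral of the last term over any bounded set is $o(1)$, by Lemma 5 and (2.4). So Theorem 4 gives $\|g^\ell(s)-g^{\ell'}(s')\|_4\le C$ for large $n$, uniformly for $(s,\ell)$ in compact subsets of $\mathbb R\times(0,\infty)$.

Let $0<\delta\le1$ and $|s-E_t|\le r\eta_t$. Move from scale $\delta\eta_t$ at $s$ up to scale $r\eta_t$, across to $E_t$, and down to scale $\eta_t$. This gives
$$\|g^{\delta\eta_t}(s)-c_t\|_4\le C\log(2r/\delta).$$

By the integral formula for $Q$, the measures $\nu^x_t$ and $\nu_t^y$ give mass at most $Cr^4(1+G_t)$ to $\{|s-E_t|\le3r\eta_t\}$. By (2.5) and Theorem 4, the number of particles in $\{|s-E_t|\le2r\eta_t\}$ obeys the same bound in $L^4$. Since $|g-g^\ell|(s)\le2\bar\mu([s-\ell,s+\ell])$,
$$\Big\|\frac1{r\eta_t}\int_{|s-E_t|\le r\eta_t}|g-g^{\delta\eta_t}|\,ds\Big\|_4\le C\delta r^3(1+G_t).\tag{4.3}$$
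Take $\delta=r^{-3}(1+G_t)^{-1}$. ∎

Choose $R=R_n\to\infty$ so slowly that (4.1) holds for all $r\le4R$, and
$$\sup_{t\in[-S,0]}\ \sup_{z\in\mathbb H,\ |z|=3R/2}\eta^2|M_t^x(z)-M_t^y(z)|\le1.\tag{4.4}$$
This is possible because, for fixed $R$, the left side of (4.4) is $o(1)$ by Lemma 5 and (2.4).

Let $\chi(s)=\chi_1(s/R)$, where $0\le\chi_1\le1$ is smooth, equals $1$ on $[-\frac12,\frac12]$, and is supported in $[-1,1]$. Define
$$P_t(s)=\operatorname{Im}\frac1{s-z_t},\qquad\psi_t=\chi P_t,$$
$$H_t=\int g_t\psi_t\,ds,\qquad D_t=\int|g_t|\psi_t\,ds,\qquad O_t=\int|g_t-c_t|\psi_t\,ds.$$
Our aim is to make $D_t$ small. For large $n$ we have $3\le\int\psi_t\le\pi$, so
$$|c_t|\le D_t+O_t,\qquad D_t\le|H_t|+2O_t.\tag{4.5}$$
A dyadic decomposition and (4.1) give
$$O_t\le C\sum_{1\le2^k\le4R}2^{-k}\omega_t(2^k),\qquad\|O_t\|_4\le C\log(2+G_t).\tag{4.6}$$

### 4.2 An exact identity

Consider couplings in which $B^x$ and $B^y$ are Brownian families in a common filtration. A coupling is *synchronous* while $dB_i^x=dB_i^y$ for all $i$. Define
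$$\mathcal A\psi(s)=\int\frac{\psi(p)-\psi(s)-\psi'(s)(p-s)}{(p-s)^2}\,\bar\mu(dp)+\kappa\psi''(s)-\bar a\psi'(s).$$
For a particle $p$ of either system, let $\sigma(p)$ be the sign $\sigma_i$ of its label.

**Lemma 8.** *In any coupling, $H$ has drift*
$$\int g\,(\partial_t+\mathcal A)\psi\,ds-(a^x-a^y)\int\psi\,d\bar\mu$$
*and martingale part $d\mathcal M=\sqrt{2/\beta}\sum_i\big(\psi(x_i)dB_i^x-\psi(y_i)dB_i^y\big)$. While the coupling is synchronous, $D$ is a continuous semimartingale with drift*
$$\int|g|\,(\partial_t+\mathcal A)\psi\,ds-(a^x-a^y)\int\sigma\psi\,d\bar\mu-2\iint\frac{\psi(p)\,(\sigma(p)g(s))_-}{(s-p)^2}\,ds\,\bar\mu(dp).\tag{4.7}$$

*Proof.* Let $\phi(s)=\int_{-\infty}^s\psi$. Then $H=\sum_i(\phi(x_i)-\phi(y_i))$ and $D=\sum_i|\phi(x_i)-\phi(y_i)|$.

With $K(s,p)=(\psi(s)-\psi(p))/(s-p)$, we have
$$\sum_{i\ne j}\frac{\psi(x_i)}{x_i-x_j}=\frac12\iint K\,d\mu^xd\mu^x-\frac12\int\psi'\,d\mu^x.$$
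Subtracting the same expression for $y$ gives
$$\int\Big(\int K(s,p)\,\bar\mu(dp)-\tfrac12\psi'(s)\Big)(\mu^x-\mu^y)(ds).$$
If $f$ vanishes at $\pm\infty$, then $\int f\,d(\mu^x-\mu^y)=\int gf'\,ds$. Itô's formula now gives the assertion for $H$.

In a synchronous coupling, $u_i=x_i-y_i$ is absolutely continuous when both particles are finite. Hence $d|u_i|=\sigma_i\,du_i$. Since $\phi(x_i)-\phi(y_i)$ is $u_i$ times a smooth nonnegative function, the product rule gives
$$dD=\sum_i\sigma_i\,d\big(\phi(x_i)-\phi(y_i)\big).$$

Put $X_i=x_i\vee y_i$ and $Y_i=x_i\wedge y_i$, and consider a time at which neither system has a collision. The interaction term of $dD$ indexed by $(i,j)$ is
$$\frac{\psi(X_i)}{X_i-X_j}-\frac{\psi(Y_i)}{Y_i-Y_j}\ \text{ if }\sigma_i=\sigma_j,\qquad\frac{\psi(X_i)}{X_i-Y_j}-\frac{\psi(Y_i)}{Y_i-X_j}\ \text{ if }\sigma_i\ne\sigma_j.$$
Here fractions involving an infinite particle are zero.

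The pair $(X,Y)$ has counting difference $|g|$ and the same average measure $\bar\mu$. If the first expression applied to every $(i,j)$, the calculation for $H$ would therefore give the first two terms of (4.7). When $\sigma_i\neq\sigma_j$, the first expression exceeds the second by
$$\int_{I_j}\Big(\frac{\psi(X_i)}{(s-X_i)^2}+\frac{\psi(Y_i)}{(s-Y_i)^2}\Big)ds.$$
Since $\sum_{j:\sigma_j\ne\sigma_i}\mathbf 1_{I_j}=(\sigma_ig)_-$, summing these corrections gives the last term of (4.7). ∎

### 4.3 Localization

Below, $e_t$ denotes a nonnegative adapted process with $\sup_{t\in[-S,0]}\|e_t\|_2=o(1)$. It may change from line to line. Set
$$b_t=\frac{|\bar m_t(z_t)-\xi|}{\eta_t}+\frac{2|\kappa|}{\eta_t^2},\qquad\theta_t=\int\psi_t^2\,d\bar\mu_t,\qquad W_t=1+|\bar m_t(i)|.$$
For fixed $S$, all moments of $W_t$ are bounded, and $\theta_t=\frac12Q[\bar m_t](z_t)+O(W_t/R^2)$. Theorem 4 and Cauchy's formula give
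$$\|b_t\|_2+\big\|\theta_t-\tfrac12Q[M_t](z_t)\big\|_2\le C\eta_t^{-2}+o(1).\tag{4.8}$$

**Proposition 9.** *In any coupling,*
$$dH=h\,dt+d\mathcal M,\qquad|h|\le bD+e(1+D).\tag{4.9}$$
*While the noises are independent, $d\langle\mathcal M\rangle=(4/\beta)\theta\,dt$. While the coupling is synchronous,*
$$d\langle\mathcal M\rangle\le C\big(D/\eta_t+e(1+D)\big)^2dt,\tag{4.10}$$
$$dD\le\big(bD-\theta\,(D-|H|)+e(1+D)\big)dt+d(\text{martingale}).\tag{4.11}$$
*For fixed $t$ and $w\in\mathbb H$, there is $C_{t,w}$, independent of $S$, such that for large $n$*
$$|m_t^x(w)-m_t^y(w)|\le C_{t,w}D_t+e_t(1+D_t).\tag{4.12}$$

*Proof.* In this proof, constants in $O(\cdot)$ may depend on $S$. By (4.1), (4.5) and (4.6),
$$\frac W{R^2}\int_{|s|\le2R}|g|\,ds=O\Big(\frac WR\big(\omega(3R)+O_t+D\big)\Big)\le e(1+D).\tag{4.13}$$

**The region $|s|>2R$.** Here $|g|$ may be very large, so we need a cancellation. Define
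$$\Gamma(z)=a^x-a^y-\int_{|s|>2R}\frac{g(s)\,ds}{(s-z)^2}=m^x(z)-m^y(z)+\int_{|s|\le2R}\frac{g(s)\,ds}{(s-z)^2}.\tag{4.14}$$
For $|s|>2R$ we have $(\partial_t+\mathcal A)\psi(s)=\int\psi(p)(s-p)^{-2}\bar\mu(dp)$. Also
$$|g|-2(\sigma g)_-=\sigma g.$$
So the contribution of $|s|>2R$ to (4.7), together with the term containing $a^x-a^y$, is exactly $-\int\sigma\psi\Gamma\,d\bar\mu$. The corresponding contribution to the drift of $H$ is $-\int\psi\Gamma\,d\bar\mu$.

The function $\Gamma$ is holomorphic in $|z|<2R$. Apply Cauchy's formula to $(r^2-z^2)^2\Gamma(z)$ on the circle $|z|=r=3R/2$, where $|r^2-z^2|=2r|\operatorname{Im}z|$. Using (4.4) and (4.14), we get
$$\sup_{|z|\le R}|\Gamma|\le\frac C{R^2}\Big(1+R\operatorname*{avg}_{|z|=r,\,z\in\mathbb H}\big(|U^x|+|U^y|\big)+\int_{|s|\le2R}|g|\,ds\Big).$$
By Theorem 4 and (4.13), $W\sup_{|z|\le R}|\Gamma|\le e(1+D)$. Since $\int\psi\,d\bar\mu=O(W)$, both contributions above are bounded by $e(1+D)$.

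This also proves (4.12). In (4.14), use $|s-w|^{-2}\le C_{t,w}\psi_t(s)$ for $|s|\le R/2$, and use (4.13) for $R/2<|s|\le2R$.

**The cutoff.** We claim that $\mathcal A(\chi P)-\chi\mathcal AP=O(W/R^2)$ on $|s|\le2R$. This difference equals
$$\int\frac{(\chi(p)-\chi(s))P(p)-\chi'(s)P(s)(p-s)}{(p-s)^2}\,\bar\mu(dp)-\bar a\chi'P+\kappa(\chi''P+2\chi'P').$$
We use $P^{(k)}(s)=O((1+|s|)^{-2-k})$, $\chi'P=O(R^{-3})$ and $\int(1+p^2)^{-1}d\bar\mu\le W$. The $\kappa$ term is $O(R^{-4})$.

For $|p|\le4R$, the integrand is $O(R^{-2}(1+p^2)^{-1})$. This is immediate if $|p-s|\ge R/8$. Otherwise the integrand vanishes unless $|p|,|s|\ge3R/8$, and then it is $O(R^{-4})$ by Taylor's formula.

For $|p|>4R$, the part containing $P(p)$ obeys the same bound. What remains is
$$-\chi'(s)P(s)\Big(\bar a+\int_{|p|>4R}\frac{\bar\mu(dp)}{p-s}\Big).$$
Comparison with $\operatorname{Re}\bar m(i)=\bar a+\int p(1+p^2)^{-1}d\bar\mu$ shows that the bracket is $O(RW)$. This proves the claim. By (4.13), the cutoff contributes at most $e(1+D)$ to either drift.

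**The main term.** A direct calculation gives
$$(\partial_t+\mathcal A)P_t(s)=\operatorname{Im}\Big(\frac{\bar m_t(z_t)-\xi}{(s-z_t)^2}+\frac{2\kappa}{(s-z_t)^3}\Big).$$
Its absolute value is at most $b_tP_t(s)$, so it contributes at most $bD$. This proves (4.9).

**Dissipation.** For real $s$, the points $(s-z_t)^{-1}$ lie on a circle of diameter $1/\eta_t$. Hence $(s-p)^{-2}\ge P(s)P(p)\ge\psi(s)\psi(p)$. For either sign $\sigma$, we have $2\int(\sigma g)_-\psi\,ds=D-\sigma H\ge D-|H|$. So the part $|s|\le2R$ of the last term of (4.7) is at most $-\theta(D-|H|)$. This proves (4.11).

**Brackets.** The formula for independent noises is immediate. In the synchronous case,
$$\sum_i(\psi(x_i)-\psi(y_i))^2\le\Big(\int|g||\psi'|\,ds\Big)^2,\qquad |\psi'|\le\psi/\eta_t+O(R^{-3})\mathbf 1_{[-R,R]}.$$
Together with (4.13), this gives (4.10). ∎

## 5. Proof of Theorem 1

In this section, limits and the notation $O_{\mathbb P}$ (bounded in probability) refer to $n\to\infty$, followed by $S\to\infty$ if $T=\infty$. Run the two systems independently until time $-S$. Their labels will be chosen at that time.

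We use Lenglart's inequality in the following form. Suppose $0\le Y_t\le A_t+\mathcal K_t$ on a bounded interval. Here $A$ is continuous, adapted and increasing, and $\mathcal K$ is a continuous local martingale starting at $0$. Then
$$\mathbb P(\sup Y>K\delta)\le K^{-1}+\mathbb P(\sup A\ge\delta).\tag{5.1}$$
Indeed, $\delta+\mathcal K$, stopped once $A\ge\delta$, is a nonnegative supermartingale.

We first construct a coupling and a deterministic time $t_*\to-T$ such that
$$D_{t_*}\to0\text{ in probability, and the coupling is synchronous after }t_*.\tag{5.2}$$

### Case 1: $T<\infty$, or $M$ is nonconstant

Take $t_*=-S$. We claim that $G_{t_*}$ is bounded and that, for both systems,
$$\|U_{t_*}(E_{t_*}+\eta_{t_*}\zeta)\|_4\to0\qquad\text{for each }\zeta\in\mathbb H.\tag{5.3}$$

If $T<\infty$, this follows from Lemma 5, because each system has run for a time $o(1)$.

If $T=\infty$, then (2.6) gives
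$$M_t'(z_t)=\frac1{|t|+1/M'(z_0)},\qquad\frac{\operatorname{Im}M_t(z_t)}{\eta_t}=\frac1{|t|+1/v}.$$
The difference is $O(t^{-2})$. So $G_t$ is bounded, while $\eta_t\operatorname{Im}M_t(z_t)=v\eta_t\to\infty$. By their integral formulas, $L$ and $G$ change by bounded factors when $z_t$ is replaced by $E_t+\eta_t\zeta$, locally uniformly in $\zeta$. Lemma 6 now gives (5.3).

By (2.5), (4.2), (5.3) and bounded convergence, for fixed $r$ and $\delta$ we have, at $t=t_*$,
$$\sup_{|s-E_t|\le r\eta_t}\|g_t^{\delta\eta_t}(s)-c_t\|_4\to0.$$
Combining this with (4.3) and letting $\delta\to0$ gives $\|\omega_{t_*}(r)\|_4\to0$ for each $r$. The series in (4.6) is dominated using (4.1), so $\|O_{t_*}\|_4\to0$.

Let $k$ be an integer nearest to $c_{t_*}$. Since $g$ is integer-valued, $|g-k|\le2|g-c_{t_*}|$. Shift the labels so that $g$ becomes $g-k$, and couple synchronously from then on. Then $D_{t_*}\le2O_{t_*}$, which proves (5.2).

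### Case 2: $T=\infty$ and $M$ is constant

We use independent noises to bring $H$ to zero, and then use the dissipation in (4.11) to make $D$ small.

Now $M_t\equiv\xi$, so $Q[M_t](z_t)=v/\eta_t$ and $\|O_t\|_4\le C\log S$. Put $t_1=-S^{1/2}$ and $t_*=-S^{1/4}$. By (4.8),
$$\int_{-S}^{t_1}\theta\,dt=\tfrac14\log S+O_{\mathbb P}(1),\qquad\int_{t_1}^{t_*}\theta\,dt=\tfrac18\log S+O_{\mathbb P}(1).\tag{5.4}$$

Choose the labels so that $|H_{-S}|\le2$. Let $\tau$ be the minimum of $t_1$ and the first zero of $H$. Use independent noises until $\tau$, and synchronous noises afterwards. By Lévy's characterization and uniqueness for (1.1), both systems keep their laws.

Let $\tau'$ be the first time that $|H|=\log S$. By (4.5), $\|D_t\mathbf 1_{t\le\tau'}\|_2\le C\log S$. Also $\int_{-S}^{t_*}\eta_t^{-2}dt\le CS^{-1/4}$. So (4.8), (4.9) and (4.10) give
$$\mathbb E\int_{-S}^{t_*\wedge\tau'}|h|\,dt+\mathbb E\int_{-S}^{t_*\wedge\tau'}\mathbf 1_{t>\tau}\,d\langle\mathcal M\rangle\le CS^{-1/4}\log^2S+o(1).\tag{5.5}$$

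**$H$ hits zero.** Write $\mathcal M$, started from $0$ at time $-S$, as a time-changed Brownian motion. With probability tending to one, the following three events occur:

* This Brownian motion visits both $4$ and $-4$ before time $(\log S)/(2\beta)$, and before its modulus reaches $\frac12\log S$.
* $\int_{-S}^{t_*\wedge\tau'}|h|\,dt\le1$.
* $(4/\beta)\int_{-S}^{t_1}\theta\,dt>(\log S)/(2\beta)$.

On these events, suppose that $H$ has no zero up to time $t_1\wedge\tau'$. The noises are then independent up to that time. Either $|\mathcal M|$ has reached $\frac12\log S$, or its bracket has exceeded $(\log S)/(2\beta)$. In both cases $\mathcal M$ has visited $\pm4$, so $H$ has taken both signs, a contradiction.

Thus $H_\tau=0$ and $\tau<\tau'$ with probability tending to one. By (5.5) and Doob's inequality, $|H|\le S^{-1/10}$ on $[\tau,t_*\wedge\tau']$ with probability tending to one. This forces $\tau'>t_*$, and so
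$$\mathbb P\Big(\sup_{[t_1,t_*]}|H|\le S^{-1/10}\Big)\to1.\tag{5.6}$$

**$D$ decays.** On $[t_1,t_*]$ the coupling is synchronous. Let $Y_t=D_t\exp\int_{t_1}^t(\theta-b-e)$. By (4.11), inequality (5.1) applies with
$$A_t=D_{t_1}+\int_{t_1}^t\exp\Big(\int_{t_1}^s\theta\Big)\big(\theta_s|H_s|+e_s\big)ds.$$
By (4.5), (5.4) and (5.6), $A_{t_*}=O_{\mathbb P}(\log S+S^{1/8-1/10})$. The same bound therefore holds for $Y_{t_*}$. Since $\int(b+e)\,dt=O_{\mathbb P}(1)$, another use of (5.4) gives
$$D_{t_*}=O_{\mathbb P}\big(S^{-1/8}\log S+S^{-1/10}\big).$$
This proves (5.2).

### Conclusion

On $[t_*,0]$, drop the nonpositive term $-\theta(D-|H|)$ from (4.11). Apply (5.1) to
$$Y_t=D_t\exp\Big(-\int_{t_*}^t(b+e)\Big),\qquad A_t=D_{t_*}+\int_{t_*}^te.$$
By (4.8), $\mathbb E\int_{t_*}^0(b+e)\,dt\le C/v+o(1)$, with $C$ independent of $S$. Hence $\sup_{[t_*,0]}D\to0$ in probability.

By (4.12), $m_t^x(w)-m_t^y(w)\to0$ in probability for every $t\in(-T,0]$ and $w\in\mathbb H$, all in the same coupling. For $t<-T$, both fields converge to the deterministic function $M_t$.

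The marginal laws do not depend on $S$, and subsequential limits are continuous. So any subsequential limits of $m^x$ and $m^y$ have the same law. Applying this to two subsequences of a single sequence, and using tightness, proves convergence. Applying it to two different sequences proves that the limit depends only on $(\beta,M,T)$. Convergence of the point measures follows from (2.4) and (2.5). ∎

## 6. Identifying the limits

Let $p_i=x_i^n(-T_n)/T_n$, and define
$$Z_n(w)=T_n(w-a_n)+\sum_i\frac1{w-p_i}.\tag{6.1}$$
By (2.2), for $z,w\in\mathbb H$,
$$Z_n(w)=z\iff w=M_0^n(z)+z/T_n.\tag{6.2}$$

Suppose that $T_n\to\infty$, that $Z_n\to Z$ locally uniformly on $\mathbb H$, and that $\Omega_Z\neq\emptyset$. By (6.2) and Montel's theorem, $M_0^n$ converges to a function $M$ with $M\circ Z=\mathrm{id}$ on $\Omega_Z$. Analytic continuation gives $Z\circ M=\mathrm{id}$ on $\mathbb H$. Thus
$$\text{(H) holds, and }Z:\Omega_Z\to\mathbb H\text{ is a bijection with inverse }M.\tag{6.3}$$

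### Proof of Corollary 3

Let $F(\omega)=\omega+t\sum_i(\omega-X_i)^{-1}$. For the process (1.2),
$$T_n=t/\ell^2,\qquad p_i=\ell(X_i-\operatorname{Re}q)/t,\qquad Z_n(w)=\big(F(\operatorname{Re}q+tw/\ell)-E\big)/\ell.$$

**(a)** Put $f(w)=\sum_i(p_i-w)^{-1}$ and $\Sigma=\sum_i(1+p_i^2)^{-2}$. By hypothesis, $\Sigma\to\infty$. We have
$$T_n=\operatorname{Im}f(i)\ge\Sigma,\qquad Z_n(i)=0,\qquad Z_n'(i)=-\gamma[f](i),\qquad\operatorname{Re}Z_n'(i)=2\Sigma.$$
By (2.3), $|Z_n''(i)|\le3|Z_n'(i)|$. Also $|Z_n'''|\le C\Sigma$ on $|w-i|\le\frac12$. Hence $Z_n(i+u/Z_n'(i))\to u$ locally uniformly in $u\in\mathbb C$. By Hurwitz's theorem, each $z\in\mathbb H$ has a preimage under $Z_n$ tending to $i$. So (6.2) gives $M_0^n\to i$.

For real $q$, put $d_i=X_i-q$ and $u=tw/\ell$. Since $ts_2=1$,
$$Z_n(w)=-\frac t\ell\Big(s_3u^2+\sum_i\frac{u^3}{d_i^4\,(1-u/d_i)}\Big).$$

**(b)** Here $u=|s_3|^{-1/3}w$, and $\max_i|u/d_i|\le|u|s_4^{1/4}\to0$. So $Z_n(w)=w^2+O(s_4|s_3|^{-4/3})$ on compact sets. By Cauchy–Schwarz, $T_n=s_2|s_3|^{-2/3}\ge|s_3|^{4/3}/s_4\to\infty$.

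**(c)** Here $u=s_4^{-1/4}w$, and $\max_i|u/d_i|\to0$ by hypothesis. So $Z_n(w)\to cw^2-w^3$. Also $T_n=s_2s_4^{-1/2}\ge s_4^{1/2}\min_id_i^2\to\infty$.

In (b) and (c), apply (6.3). In all three cases $M(iy)=o(y)$, so Theorem 1 and the Remark in Section 2 give convergence at all times.

To name the limits in (a) and (b), start all particles at $0$ and take $t=1$. Then $X(1)$ is the Gaussian $\beta$-ensemble, with density proportional to $\prod_{i<j}|x_i-x_j|^\beta e^{-\beta\sum x_i^2/4}$.

* The choice $q=i\sqrt N$ satisfies (a). The points $\sqrt N\,X_i(1)$ converge to $\mathrm{Sine}_\beta$ with intensity $1/\pi$ [VV].
* The choice $q=\sqrt N$ satisfies (b). The points $N^{1/6}(X_i(1)-2\sqrt N)$ converge to $\mathrm{Airy}_\beta$ [RRV].

By Theorem 1, these examples identify the limits in general. ∎

The Pearcey$_\beta$ process exists because (c) is satisfied by $N/2$ particles at each of $\pm1$, with $q=0$.

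### Proof of Theorem 2

**Every listed function occurs.** Constants occur by Corollary 3(a), after changing $\ell$ and $\alpha$.

For (1.3), by (6.3) it suffices to approximate $Z$ by functions (6.1) with $T_n\to\infty$. By truncating the series and using a diagonal argument, we may assume that $Z$ is a finite sum of terms $(w-p_j)^{-1}$ plus $c_0+c_1w+c_2w^2-dw^3$.

Placing $k$ poles at a distant point $p$ contributes
$$-k\big(p^{-1}+wp^{-2}+w^2p^{-3}+w^3p^{-4}\big)+O(k|p|^{-5}).$$
Place $\lfloor|c_2|n^3\rfloor$ poles at $-\operatorname{sgn}(c_2)n$, and $\lfloor dn^4/2+n^3\rfloor$ poles at each of $\pm n$. Together they contribute $c_2w^2-dw^3+o(1)$, plus a real affine function whose slope tends to $-\infty$. Choose $T_n$ and $a_n$ so that the total affine part is $c_0+c_1w$. Then $T_n\to\infty$, as required.

**No other function occurs.** Suppose (H) holds with $T=\infty$ and $M'(z_0)\ne0$. By (6.2), $Z_n$ converges near $w_0=M(z_0)$ to the local inverse of $M$. Therefore
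$$2(\operatorname{Im}w_0)^2\sum_i|p_i-w_0|^{-4}=\operatorname{Re}Z_n'(w_0)-\frac{\operatorname{Im}Z_n(w_0)}{\operatorname{Im}w_0}$$
is bounded. Along a subsequence, the measures $\sum_i(1+p_i^2)^{-2}\delta_{p_i}$ converge weakly on $\mathbb R\cup\{\infty\}$. Vague limits of point measures are point measures, so the limit has the form $\sum_j(1+p_j^2)^{-2}\delta_{p_j}+d\delta_\infty$. Hence
$$Z_n'''(w)\to-6d-6\sum_j(w-p_j)^{-4}$$
locally uniformly on $\mathbb C\setminus\{p_j\}$. Integrating from $w_0$ shows that $Z_n$ converges on this set. The limit $Z$ is real on the real axis and has the displayed third derivative, so it has the form (1.3). Since $Z(w_0)=z_0$, statement (6.3) applies.

**The law determines $M$.** Let $m$ have law $\mathcal L_\beta(M,\infty)$. If $M$ is constant, Theorem 4 gives $m_{-S}(Sw)\to M$ in probability as $S\to\infty$.

Otherwise put $Y_S(w)=S(w-M_{-S}(Sw))$. By (2.6), $Y_S(w+Z(w)/S)=Z(w)$ on $\Omega_Z$. So $Y_S\to Z$ locally uniformly on $\Omega_Z$. Since $G_{-S}$ is bounded, $Y_S'''$ is locally bounded on $\mathbb H$. By Vitali's theorem, $Y_S\to Z$ on all of $\mathbb H$. Lemma 6, used as in (5.3), then gives
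$$S\big(w-m_{-S}(Sw)\big)\to Z(w)\quad\text{in probability, for every }w\in\mathbb H.$$
So the law determines which of the two cases holds, and it determines $M$. ∎
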